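\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\db{\bar\partial}
\def\ve{\varepsilon}
\def\be{\mathbf{e}}

\title{The Brjuno condition in Ueda's foliation problem\\ for complex tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a non-torsion line bundle of degree zero on an elliptic curve. We prove that the curve is a leaf of a holomorphic foliation in every embedding with normal bundle $L$ if and only if $L$ satisfies the Brjuno condition. For tori of any dimension and codimension, we obtain a foliation under a condition implied by Brjuno's, with no splitting hypothesis. The Brjuno condition ceases to be necessary once the dimension or the codimension exceeds one.
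\end{abstract}

\section{Introduction}

Let $C$ be an $n$-dimensional complex torus, embedded in a complex manifold $M$ of dimension $n+d$ with unitary flat normal bundle $N$. We call the embedding \emph{foliated} if $C$ is a leaf of a non-singular holomorphic foliation of one of its neighborhoods. It is \emph{vertically linearizable} if the foliation can be chosen with holonomy equal to the unitary monodromy of $N$. It is \emph{linearizable} if $C$ has a holomorphic tubular neighborhood. Our question is which bundles $N$ force every embedding to be foliated.

For $n=d=1$, Arnold \cite{Ar} proved linearizability when $N$ is Diophantine. Ueda \cite{Ue} constructed foliations near curves of any genus, and Koike \cite{Ko} treated higher codimension, again for Diophantine bundles. For embeddings with $TM|_C$ split, Gong and Stolovitch \cite{GS1} gave criteria in terms of the norms of the cohomological operators in each degree; see also \cite{GS2}. Stolovitch and Wu \cite{SW} proved that a torus is foliated if $TM|_C$ splits and $N$ is vertically strongly Diophantine. Ogawa \cite{Og} showed that an elliptic curve in a surface is linearizable as soon as $N$ satisfies the Brjuno condition
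\[
\sum_{i\ge1}2^{-i}\log\max_{1\le j\le 2^i}\frac1{\operatorname{dist}(N^j,\mathcal O_C)}<\infty .
\]

Less is known in the opposite direction. There are non-linearizable embeddings when $N$ is extremely well approximated by torsion bundles \cite{Ar,IP}, and Filip and Tosatti \cite{FT} found some in rational surfaces. Suspensions of the germs of Yoccoz \cite{Yo} realize the non-Brjuno bundles with cyclic monodromy, but they are foliated by construction. Mishustin \cite{Mi} gave a non-foliated example with trivial normal bundle.

Our main result is the exact criterion for elliptic curves in surfaces.

\begin{thm}\label{A}
Let $L$ be a non-torsion line bundle of degree zero on an elliptic curve $C$. The following are equivalent.
\begin{enumerate}
\item[(a)] $L$ satisfies the Brjuno condition.
\item[(b)] Every embedding of $C$ in a surface with normal bundle $L$ is foliated.
\item[(c)] Every such embedding is vertically linearizable.
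\item[(d)] Every such embedding is linearizable.
\end{enumerate}
If (a) fails, there is a non-foliated embedding that retracts holomorphically onto $C$.
\end{thm}

The implication (a)$\Rightarrow$(d) is Ogawa's. What is new is (b)$\Rightarrow$(a), the analogue of Yoccoz's theorem. The next two statements concern all dimensions; their terms are explained in Definitions \ref{def} and \ref{defV}.

\begin{thm}\label{B}
Let $C$ be a complex torus embedded with a non-resonant unitary flat normal bundle $N$ of any rank. If $N$ satisfies condition (S), and in particular if it satisfies the Brjuno condition, then the embedding is vertically linearizable.
\end{thm}

\begin{thm}\label{C}
\begin{enumerate}
\item[(a)] On every torus and in every rank $d\ge2$, there is a non-resonant $N$ that satisfies (S) but not the Brjuno condition.
\item[(b)] Let $N$ be non-resonant, with exponents in a Diophantine subspace. Then every embedding with normal bundle $N$ is foliated, with no further arithmetic condition. On almost every torus of dimension $n\ge2$, this includes non-Brjuno bundles of every rank.
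\end{enumerate}
\end{thm}

Theorem \ref{B} contains the theorem of \cite{SW}. Together, the three theorems show that the Brjuno condition is the exact criterion, for all tori and all non-resonant bundles, precisely when $n=d=1$. For other $(n,d)$ we obtain the exact criterion only for the bundles of Corollary \ref{cor}. We do not answer the question raised in \cite{FT} about the necessity of the Brjuno condition among blow-ups of $\mathbb P^2$.

The main difficulty in Theorem \ref{A} is that each near-resonance may shrink the linearizing domain by a factor close to $1$, so the effects of infinitely many of them must be made to multiply. There is no one-dimensional map to renormalize. Instead, we keep an approximate linearizing disc that reaches the boundary of the domain on which perturbations are bounded. A Faber-type estimate then provides a small perturbation that excites the next resonance. This creates a compact curve and a new disc with the same property. Compact curves close to $C$ in turn obstruct foliations.

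Creating such curves is the materialization of resonances of \cite{Ar,IP}. The accumulation of their effects is modelled on one-dimensional dynamics \cite{Yo,BC}. We also use averaging as in \cite{Ne}, and polynomial dependence on parameters as in \cite{PM}. The majorants behind (S) are those of Siegel, Brjuno and P\"oschel \cite{Br,Po}. The use of commuting fields in Theorem \ref{C}(b) is in the spirit of \cite{St}.

Section 2 introduces the arithmetic conditions and the models for neighborhoods. Section 3 contains the proofs.

\section{Setting}

The letters $K$ and $c$ denote positive constants that may change from line to line.

\subsection{Small divisors}

Write $C=\C^n/\Lambda$. Let $\Lambda^*$ be the lattice of real linear forms on $\C^n$ that are integral on $\Lambda$. For a real linear form $\xi$, put $\chi_\xi=e^{2\pi i\xi}$ and $\|\xi\|=\operatorname{dist}(\xi,\Lambda^*)$. Let $L_\theta$ be the quotient of $\C^n\times\C$ by the maps $(z,v)\mapsto(z+\lambda,\chi_\theta(\lambda)v)$, $\lambda\in\Lambda$. Its sections have Fourier series in the $\chi_\xi$ with $\xi\in\theta+\Lambda^*$.

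Since $\Lambda$ is abelian, $N=L_{\theta_1}\oplus\dots\oplus L_{\theta_d}$. We call the $\theta_j$ the \emph{exponents} of $N$. Objects on $N$ are written in the coordinates $(z,v)\in\C^n\times\C^d$ and are understood to be $\Lambda$-equivariant. Let $\be_1,\dots,\be_d$ be the standard basis of $\Z^d$.

\begin{defn}\label{def}
For $Q\in\N^d$ with $|Q|\ge2$, and for $m\ge2$, set
\[
\ve_Q=\min\bigl(1,\min_j\|Q\cdot\theta-\theta_j\|\bigr),\qquad \omega(m)=\min_{2\le|Q|\le m}\ve_Q .
\]
The bundle $N$ is \emph{non-resonant} if all $\ve_Q$ are positive. It satisfies the \emph{Brjuno condition} if moreover $\sum_i2^{-i}\log(1/\omega(2^i))<\infty$. Define $\eta_{\be_j}=1$ and
\[
\eta_Q=\ve_Q^{-1}\max\{\eta_{Q_1}\cdots\eta_{Q_p}:\ Q=Q_1+\dots+Q_p,\ p\ge2,\ Q_i\ne0\}.
\]
A non-resonant $N$ satisfies \emph{condition (S)} if $\eta_Q\le K^{|Q|}$ for all $Q$.
\end{defn}

The hypothesis of \cite{SW} gives $\ve_Q\ge c|Q|^{-K}$, and hence the Brjuno condition.

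\begin{defn}\label{defV}
Let $V$ be a real vector space of dimension $k<n$ spanned by elements of $\Lambda^*$. Let $H$ be the largest complex subspace of $\C^n$ annihilated by $V$. We call $V$ \emph{Diophantine} if $\dim_\C H=n-k$ and $\bigl|\xi|_H\bigr|\ge c|\xi|^{-K}$ for all $\xi\in\Lambda^*\setminus V$.
\end{defn}

For almost every complex structure on $\R^{2n}/\Z^{2n}$, all such $V$ are Diophantine. Indeed, $H$ is then a generic non-zero real subspace of the rational space $V^\perp$, and the Borel--Cantelli lemma applies.

The number $\eta_Q$ is a maximum over rooted trees. Each leaf has a label in $\{1,\dots,d\}$, and each internal vertex has at least two children. The multi-index $Q(x)$ counts the labels below the vertex $x$, and equals $Q$ at the root. The weight of the tree is the product of $\ve_{Q(x)}^{-1}$ over its internal vertices.

Fix $j$ and $\delta>0$, and \emph{mark} the internal vertices with $\|Q(x)\cdot\theta-\theta_j\|<\delta$. They form a forest. Suppose that $x$ is marked and has at most one child in this forest. The \emph{increment} of $x$ is the set of leaves that lie below $x$ but not below that child. Increments are non-empty and disjoint, and there are at most twice as many marked vertices as increments. The multi-index $R$ of an increment satisfies
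\begin{equation}\label{incr}
|R|\ge2\ \text{ and }\ \|R\cdot\theta-\theta_j\|<\delta,\qquad\text{or else}\qquad \|R\cdot\theta\|<2\delta .
\end{equation}

\begin{lemma}[cf.\ \cite{Br,Po}]\label{count}
The Brjuno condition implies (S).
\end{lemma}

\begin{proof}
Take $\delta=\omega(m)/2$. By \eqref{incr}, $\ve_R$ or $\ve_{R+\be_j}$ is less than $\omega(m)$, so $|R|\ge m$. Hence at most $2d|Q|/m$ vertices have $\ve_{Q(x)}<\omega(m)/2$. There are fewer than $|Q|$ internal vertices, so
\[
\log\eta_Q\le|Q|\log\frac2{\omega(2)}+\sum_{i\ge1}\frac{2d|Q|}{2^i}\log\frac2{\omega(2^{i+1})}.\qedhere
\]
\end{proof}

\subsection{Coordinates near the torus}

\begin{lemma}\label{coord}
A neighborhood of $C$ in $M$ can be identified with a neighborhood of the zero section of $N$ in such a way that a $C^1$ function is holomorphic on $M$ exactly when it is holomorphic in $v$ and is annihilated by
\[
D_l=\db_l+A_l(z,v)\cdot\partial_z+B_l(z,v)\cdot\partial_v,\qquad \db_l=\partial/\partial\bar z_l,\quad 1\le l\le n.
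\]
The $D_l$ commute. Their coefficients are real-analytic and holomorphic in $v$, with $A_l=O(v)$ and $B_l=O(v^2)$.
\end{lemma}

\begin{proof}
We use the standard holomorphic exponential map. Choose a real-analytic Hermitian metric $h(p,\bar p)$ on $M$. For fixed $q$, its polarization $h(p,\bar q)$ trivializes $TM$ holomorphically near $q$. Thus each vector of $T_qM$ extends to a holomorphic vector field near $q$, along which we flow from $q$ for time one. On $(TC)^\perp\simeq N$ this gives a real-analytic tubular neighborhood that is holomorphic on each fibre.

In these coordinates, $M$ has local holomorphic charts of the form $x=z+O(v)$, $y=v+O(v^2)$. The linear system $D_lx=D_ly=0$ determines $A_l$ and $B_l$, and gives the stated orders. The bracket $[D_k,D_l]$ is a combination of $\partial_z$ and $\partial_v$ that annihilates $x$ and $y$, so it vanishes.
\end{proof}

\subsection{Fibred neighborhoods of an elliptic curve}

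Here $n=d=1$, $L=L_\theta$ and $\db=\partial/\partial\bar z$. A \emph{field} on $L$ is a continuous function $\beta(z,v)$ on $\C\times\{|v|<r\}$, holomorphic in $v$, such that
\[
\beta(z,0)=0,\qquad \beta(z+\lambda,\chi_\theta(\lambda)v)=\chi_\theta(\lambda)\beta(z,v).
\]
We write $\|\cdot\|_r$ for the supremum over $|v|<r$.

A \emph{gauge map} is an equivariant continuous map $(z,w)\mapsto(z,\Phi(z,w))$ that is univalent in $w$, has $\Phi(z,0)=0$, and has a continuous distributional derivative $\db\Phi$. Compositions are taken in the fibre variable. The chain rule holds, by mollification, so $\Phi$ carries the solutions of $\db s=(\Phi^*\beta)(z,s)$ to solutions of $\db s=\beta(z,s)$, where
\[
\Phi^*\beta=\bigl(\beta(z,\Phi)-\db\Phi\bigr)/\Phi_w .
\]

Over a small disc, with Cauchy transform $\mathcal C$, the equation $s=w+\mathcal C[\beta(\cdot,s)]$ is solved by contraction, holomorphically in $w$. This gives charts $(z,w)$ in which $\beta$ becomes $0$, and their transition maps are holomorphic. We obtain a complex surface $M_\beta$, fibred over $C$, whose local holomorphic sections are the solutions of $\db s=\beta(z,s)$. If $\beta=O(v^2)$, its zero section is a copy of $C$ with normal bundle $L$.

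\begin{lemma}\label{dbar}
In supremum norms, $\db^{-1}$ has norm at most $K/\|\theta'\|$ on continuous sections of a non-trivial $L_{\theta'}$. It has norm at most $Km$ on continuous $m\Lambda$-periodic functions of mean zero. If $|f|$ and $|\db f|$ are at most $2$ on $\C$, then $|f(z)-f(z')|\le K|z-z'|^{1/2}$.
\end{lemma}

\begin{proof}
The Cauchy--Pompeiu formula gives the last assertion, and also $\sup|f|\le K(\|f\|_{L^2(C)}+\sup|\db f|)$ for sections. Combine this with Parseval's identity, and rescale $z$ for the second assertion.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{B}}

In the coordinates of Lemma \ref{coord}, we look for $\Phi=w+\sum_{|Q|\ge2}\Phi_Q(z)w^Q$ with
\begin{equation}\label{leaf}
R_l:=B_l(z,\Phi)-A_l(z,\Phi)\cdot\partial_z\Phi-\db_l\Phi=0,\qquad 1\le l\le n.
\end{equation}
Suppose that the terms of degree less than $m$ have been chosen so that $R_l=O(w^m)$. After the substitution $v=\Phi(z,w)$,
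\[
D_l=\db_l+A_l(z,\Phi)\cdot\partial_z+(\Phi_w^{-1}R_l)\cdot\partial_w .
\]
In degree $m$, the relation $[D_k,D_l]=0$ says that $\sum R_l\,d\bar z_l$ is $\db$-closed. The $j$-th component of its coefficient of $w^Q$ has frequencies $\xi\in\theta_j-Q\cdot\theta+\Lambda^*$, and these satisfy $|\xi|\ge\ve_Q$. We can therefore solve for $\Phi_Q$ mode by mode.

Measure sections by the sum of the moduli of their Fourier coefficients, which is a submultiplicative norm. Let $x_Q$ be the sum of the norms of $\Phi_Q$ and of its first derivatives, and put $x_{\be_j}=1$. Since $\db$ multiplies the mode $\xi$ by a vector of length comparable to $|\xi|$, the number $x_Q$ is at most $K/\ve_Q$ times the norm of the coefficient of $w^Q$ in $B(z,\Phi)-A(z,\Phi)\cdot\partial_z\Phi$.

The Taylor coefficients of degree $p$ of $A$ and $B$ have norm at most $K^p$. Each term contains at least two factors $\Phi$ or $\partial_z\Phi$, because $A=O(v)$ and $B=O(v^2)$. Hence
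\[
x_Q\le\ve_Q^{-1}\sum_{p\ge2}K^p\sum_{Q_1+\dots+Q_p=Q}x_{Q_1}\cdots x_{Q_p}.
\]
By induction $x_Q\le\eta_Q\sigma_Q$, where $\sigma=\sum\sigma_Qw^Q$ is the convergent solution of $\sigma=w_1+\dots+w_d+\sum_{p\ge2}(K\sigma)^p$ vanishing at $0$.

Under (S), the series $\Phi$ thus converges in $C^1$ near $w=0$. By \eqref{leaf}, its fibrewise inverse is annihilated by the $D_l$, and so is holomorphic on $M$. This inverse is equivariant, so its level sets form the required foliation. Lemma \ref{count} completes the proof. \qed

\subsection{Compact curves close to an elliptic curve}

In this subsection and the next, $n=d=1$ and $L=L_\theta$ is non-torsion and does not satisfy the Brjuno condition. A \emph{multisection} is a compact connected curve in $M_\beta$, disjoint from $C$, that is an unramified covering of $C$.

\begin{prop}\label{small}
For every $r>0$ there is a field $\beta=O(v^2)$ with $\|\beta\|_{1/2}\le1$ such that $M_\beta$ has a multisection contained in $\{|v|<r\}$.
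\end{prop}

Put $\ve(j)=\|j\theta\|$. Call $m$ a \emph{record} if $\ve(m)<\ve(j)$ for all $1\le j<m$. For a record, write
\[
m\theta=\nu+\xi,\qquad \nu\in\Lambda^*,\qquad |\xi|=\ve:=\ve(m).
\]
Then $\nu$ and $m$ have no common factor, so $\chi_{\nu/m}(\Lambda)$ is the group of $m$-th roots of unity. If $m^+\theta=\nu^++\xi^+$ is a later record, then $m^+\nu-m\nu^+=m\xi^+-m^+\xi$ is a non-zero element of $\Lambda^*$. Therefore
\begin{equation}\label{gap}
m^+\ge c/\ve(m).
\end{equation}

The gauge map $J(z,w)=\chi_{\xi/m}(z)w$ goes from the torsion bundle $L_{\nu/m}$ to $L$. It pulls the zero field back to $\kappa w/m$, where $\kappa=-2\pi i\,\db\xi$ is a constant with $|\kappa|\asymp\ve$.

For $\beta=\chi_{-\xi}v^{m+1}$ we find $J^*\beta=\kappa w/m+w^{m+1}$, so $\{w^m=-\kappa/m\}$ is a multisection. This proves Proposition \ref{small} if $m^{-1}\log(1/\ve(m))$ is unbounded. We may thus assume that
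\begin{equation}\label{nc}
\log(1/\ve(m))\le Km\quad\text{for all records }m.
\end{equation}

Call a record \emph{strong} if $\ve(m)\le\exp(-\log^3m)$. If $m<m'$ are consecutive strong records, then
\begin{equation}\label{between}
\ve(j)\ge\ve(m)\exp(-\log^3j)\qquad(1\le j<m').
\end{equation}
Summing over dyadic values of $j$, we see that the failure of the Brjuno condition gives
\begin{equation}\label{div}
\sum_{m\ \mathrm{strong}}m^{-1}\log(1/\ve(m))=\infty .
\end{equation}

From now on $m$ is a strong record, large in terms of $C$ and $L$ only. Primes refer to the next strong record $m'$. We put
\[
\ell=\log m,\qquad \mu=\ell^{10}/m,\qquad \delta=e^{-\ell^2},\qquad \gamma=\frac{\log(1/\ve)-2\ell^2}{m}\ge\frac{\log(1/\ve)}{2m}.
\]
We write $f\lesssim g$ if $f\le m^Kg$ with $K$ independent of $m$.

The first lemma carries us from one strong record to the next with almost no loss of radius.

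\begin{lemma}\label{kam}
Let $\max(\ve,\mu')\le\sigma\le1/8$. Let $b=O(w^2)$ be a field on $L$ with $\|b\|_{1-\sigma}\le\exp(-\log^4(1/\ve))$. Then there is a gauge map $\phi=w+O(w^2)$ on $\{|w|<1-2\sigma\}$ with $|\phi-w|\le\sigma/2$ and $|\phi^*b|\le\frac12e^{-\ell'^3}$.
\end{lemma}

\begin{proof}
Put $p_i=\min(2^i,m')$, $\sigma_i=\sigma/(2(i+1)^2)$, $r_0=1-\sigma$ and $r_{i+1}=r_i-\sigma_i$. Starting from $b_0=b$, we construct fields $b_i=O(w^{p_i+1})$. Write $\alpha_i=\|b_i\|_{r_i}$.

Let $\db\psi_i$ be the sum of the terms $w^{j+1}$ of $b_i$ with $p_i\le j<p_{i+1}$. Their coefficients are sections of $L^{-j}$. Lemma \ref{dbar} and \eqref{between} give
\[
\|\psi_i\|_{r_i}\le K2^i\ve^{-1}e^{(i+1)^3}\alpha_i .
\]
Suppose that this is at most $\sigma_i/8$. On the disc of radius $r_i-\sigma_i/2$, the map $w+\psi_i$ is then univalent, and $b_{i+1}=(w+\psi_i)^*b_i$ is bounded by $2^{i+2}\alpha_i$. Moreover $b_{i+1}=O(w^{p_{i+1}+1})$. The Schwarz lemma gives $\alpha_{i+1}\le2^{i+2}e^{-p_{i+1}\sigma_i/2}\alpha_i$, and so
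\[
\alpha_i\le\alpha_0\,2^{(i+1)^2}\exp(-2^{i-3}\sigma/i^2)\qquad(i\ge1).
\]
For any fixed $K$ we have $\sup_{i\ge1}(Ki^3-2^{i-3}\sigma/i^2)=O(\log^3(1/\ve))$. Hence the assumed bound on $\psi_i$ holds at every step.

Stop at the first $i$ with $2^i\ge m'$, and let $\phi$ be the composite map. Since $m'\sigma\ge\ell'^{10}$, the final field is bounded by $\exp(K\ell'^2-c\ell'^8)$.
\end{proof}

The induction concerns pairs $(\beta,\Phi)$. Here $\beta=O(v^2)$ is a field that is polynomial in $v$, and $\Phi$ is a gauge map from $\{|w|<1\}\subset L$ to $L$. Such a pair is \emph{adapted to $m$} if
\[
\Phi=Rw+O(w^2)\ \text{with $R$ constant},\quad |R|\ge1/m,\quad\|\Phi\|_1\le1,\quad\|\Phi^*\beta\|_1\le e^{-\ell^3}.
\]
Its \emph{reach} is $\rho=\|\Phi\|_{1-\mu}$.

\begin{lemma}\label{step}
Let $(\beta,\Phi)$ be adapted to $m$, with $\rho\ge1/2$ and $\|\beta\|_\rho\le1$. Then there is a pair $(\beta',\Phi\circ\varphi)$ adapted to $m'$ such that:
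\begin{enumerate}
\item[(i)] $\|\beta'-\beta\|_\rho\le\delta$ and $\rho-\ell^{-7}\le\rho'\le\rho$;
\item[(ii)] $|\varphi(z,w)|\le e^{-\gamma}|w|$ for $|w|\le e^{-1/m}$;
\item[(iii)] $M_{\beta'}$ has a multisection contained in $\Phi(\{|w|\le e^{-\gamma}\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=\Phi\circ((1-\mu)J)$. This is a gauge map on $\{|w|<1+\mu\}\subset L_{\nu/m}$, with $\|F\|_1=\rho$ and
\[
F^*\beta=\kappa w/m+b_0,\qquad b_0=O(w^2),\qquad |b_0|\le2e^{-\ell^3}.
\]
The estimates of Koebe and Cauchy give $m^{-2}\le|F_w|\le2/\mu$ for $|w|\le1+\mu/2$. Choose $(z_0,w_0)$ with $|w_0|=1$ and $|F(z_0,w_0)|=\rho$. Let $\langle\cdot\rangle$ denote the mean over $z\in\C/m\Lambda$.

\medskip\noindent\emph{Step 1: exciting the resonance.} We claim that there is a polynomial field $g=O(v^2)$ with $\|g\|_\rho\le1$ such that the coefficient $\hat g(z)$ of $w^{m+1}$ in $g(z,F)/F_w$ satisfies
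\begin{equation}\label{faber}
|\langle\hat g\rangle|\gtrsim1 .
\end{equation}

Let $\Psi$ be the fibrewise inverse of $F$, and put $G=v^2\Psi_v^2\Psi^{-m-2}$. Let $S=\sum_{j=1}^mS_j(z)v^{-j}$ be the polar part of $G$ at $v=0$. Each $S_j$ is a continuous section of $L^j$. Changing variables in the residue gives $\hat g=\operatorname{Res}_{v=0}(v^{-2}gG\,dv)$.

On $|w|\le1$ we have $|\db F|=|\beta(z,F)-F_wF^*\beta|\le2$. By Lemma \ref{dbar}, for $|z-z_0|\le m^{-3}$ the point $v=F(z,w_0)$ satisfies $|v|\ge\rho(1-1/m)$. At this point $|G|=|v|^2|F_w|^{-2}\gtrsim1$. On the other hand,
\[
G(z,v)-S(z,v)=\frac1{2\pi i}\int_{F(z,\{|w|=1+\mu/2\})}\frac{G(z,\zeta)}{\zeta-v}\,d\zeta .
\]
On this contour $|\zeta-v|\gtrsim1$, by Koebe's quarter theorem. The integral is therefore $\lesssim(1+\mu/2)^{-m}\le e^{-\ell^{10}/3}$.

It follows that $\sum_j\rho^{-j}|S_j(z)|\gtrsim1$ for $|z-z_0|\le m^{-3}$. Hence $\rho^{-j}\langle|S_j|\rangle\gtrsim1$ for some $j$. Take $g=f(z)(v/\rho)^{j+1}$, where $f=\bar S_j/(|S_j|+t)$ and $t>0$ is small. Then $\hat g=\rho^{-j-1}fS_j$, which proves \eqref{faber}.

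We set $\beta'=\beta+\delta g$ and $B=F^*\beta'$. Thus $\|B\|_1\lesssim\delta$, and the linear part of $B$ is $\kappa w/m$.

\medskip\noindent\emph{Step 2: averaging.} Let $T$ denote truncation at degree $m^7$ in $w$. Consider the equivariant polynomials $\psi=O(w^2)$ of degree at most $m^7$, with continuous coefficients and $\langle\psi\rangle=0$. We solve
\[
\psi=\db^{-1}T\bigl(B(z,w+\psi)-X-X\psi_w\bigr),\qquad X=T\langle B(z,w+\psi)\rangle .
\]
The argument of $\db^{-1}$ has mean zero and is $O(w^2)$. In the norm $\|\cdot\|_{1-1/m}$, the operators $T$, $\db^{-1}$ and $\partial_w$ on these polynomials have norms $\lesssim1$. On the ball of radius $\sqrt\delta$, the right-hand side therefore has size and Lipschitz constant $\lesssim\delta$. So there is a fixed point, with $\psi$ and $\psi_w$ of size $\lesssim\delta$.

For the gauge map $\phi_1=w+\psi$ we get $\phi_1^*B=X+Y$, where $Y=O(w^{m^7+1})$ and $\|Y\|_{1-1/m}\le1$. By the Schwarz lemma,
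\begin{equation}\label{Y}
\|Y\|_{1-2/m}\le e^{-m^6}.
\end{equation}
The field $X$ is equivariant and independent of $z$, so $X=m^{-1}w\,a(w^m)$. Here $a(0)=\kappa$, and $|a(u)|\lesssim\delta$ for $|u|\le1/4$. Moreover $\|X-T\langle B\rangle\|_{1-1/m}\lesssim\delta^2$, so that $|a'(0)-m\delta\langle\hat g\rangle|\lesssim\delta^2$. By \eqref{faber},
\[
\delta\lesssim|a'(0)|\lesssim\delta .
\]

On a disc $|u|\le m^{-K}$ we have $|a'(u)-a'(0)|\le|a'(0)|/10$. Since $\ve\le e^{-\ell^3}$, the function $a$ has exactly one zero $u_0$ there, and
\[
\ve/\delta\lesssim|u_0|\lesssim\ve/\delta,\qquad |u_0a'(u_0)|\asymp\ve .
\]
On the same disc, $\kappa(1-u/u_0)/a(u)$ is bounded by $2$ and equals $1$ at the origin. We write it as $1+uh(u)$, with $|h|\lesssim1$. Note that $c\le|u_0|^{1/m}\le1-3/m$, by \eqref{nc}.

\medskip\noindent\emph{Step 3: the multisection.} Let $w_1^m=u_0$. Then $X(w_1)=0$ and $X'(w_1)=u_0a'(u_0)$. By Lemma \ref{dbar}, the operator $\db-X'(w_1)$ on $m\Lambda$-periodic functions has an inverse of norm at most $K/\ve$. Also $|X''|\le1$ near $w_1$. By \eqref{nc} and \eqref{Y}, the contraction principle gives a unique $m\Lambda$-periodic solution of
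\[
\db s=(X+Y)(z,s),\qquad |s-w_1|\le\ve^2 .
\]
The $m$ graphs obtained from the $m$ roots $w_1$ are disjoint. By uniqueness, $\Lambda$ permutes them transitively. Their image under $F\circ\phi_1$ is a multisection of $M_{\beta'}$, and the bound on $u_0$ gives (iii).

\medskip\noindent\emph{Step 4: linearizing $X$.} In the variable $u=w^m$, the field $X$ is $u\,a(u)\partial_u$. Put $\tau=|u_0|/\delta$ and $u(s)=u_0s/(1+s)$. For $|s|<1-\tau$ we have $|u(s)|<\delta$. On this disc define
\[
\Sigma(s)=se^{I(s)},\qquad I(s)=u_0\int_0^s\frac{h(u(t))}{1+t}\,dt .
\]
Then $d\log\Sigma=\kappa\,du/(u\,a(u))$. Since $\log(1/\tau)\lesssim1$ by \eqref{nc}, we have $|I|\lesssim\tau\delta$ and $|I'|\lesssim\delta$. Consequently $\Sigma$ is univalent, $|\Sigma(s)-s|\le\tau/10$, and the image of $\Sigma$ contains the disc of radius $1-2\tau$.

Define $\phi_2$ on the unit disc by
\[
\phi_2(w)^m=u(s),\qquad \Sigma(s)=(1-2\tau)w^m .
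\]
As the $m$-th root transform of a univalent function, $\phi_2$ is univalent and commutes with the $m$-th roots of unity. It satisfies
\[
\phi_2^*X=\kappa w/m,\qquad|\phi_2|\le\delta^{1/m}\le1-3/m,\qquad|\phi_2'(0)|\ge c .
\]
The Schwarz lemma gives $|s|\le|w|^m$, and hence
\begin{equation}\label{contr}
|\phi_2(w)|^m\le2|u_0||w|^m\qquad\text{for }|w|\le e^{-1/m}.
\end{equation}

Put $\sigma=\tau/(4m)$, and consider the $m$ points $w_*$ with $(1-2\tau)w_*^m=-(1-4\tau)$. They satisfy $|w_*|\le1-8\sigma$. The corresponding value of $s$ has $|1+s|\le5\tau$, so $|u(s)|\ge\delta/6$. The points $\phi_2(w_*)$ are the $m$-th roots of $u(s)$, and one of them is within $K\ell^2/m$ of $w_0$. For that point, the bound $|F_w|\le2/\mu$ yields
\begin{equation}\label{reach}
|(F\circ\phi_1\circ\phi_2)(z_0,w_*)|\ge\rho-K\ell^{-8}.
\end{equation}

\medskip\noindent\emph{Step 5: passing to $m'$.} The field $b=(F\circ\phi_1\circ\phi_2\circ J^{-1})^*\beta'$ on $L$ is $O(w^2)$. Up to the rotation $J$, it equals $Y(z,\phi_2)/\phi_2'$. Koebe's theorem gives $|\phi_2'|\ge c\sigma$ for $|w|\le1-\sigma$. By \eqref{nc} and \eqref{Y},
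\[
\|b\|_{1-\sigma}\le e^{-m^5}\le\exp(-\log^4(1/\ve)).
\]
We have $\sigma\gtrsim\ve/\delta^2$, whereas $\mu'\le K\ve\log^{10}(1/\ve)\lesssim\ve$ by \eqref{gap} and \eqref{nc}. So Lemma \ref{kam} applies and provides a map $\phi$. Put $\phi_3(z,w)=\phi(z,(1-2\sigma)w)$ and
\[
\varphi=(1-\mu)J\circ\phi_1\circ\phi_2\circ J^{-1}\circ\phi_3 .
\]

Then $\|\Phi\circ\varphi\|_1\le\rho$ and $\|(\Phi\circ\varphi)^*\beta'\|_1\le e^{-\ell'^3}$. The new linear coefficient is constant, of modulus at least $c/m\ge1/m'$. Thus the new pair is adapted to $m'$, and $\rho'\le\rho$.

By Rouch\'e's theorem, $w_*=(J^{-1}\circ\phi_3)(z_0,w)$ for some $|w|\le1-\sigma\le1-\mu'$. Hence \eqref{reach} gives (i). Finally, the Schwarz lemma gives $|\phi_3|\le|w|$ and $|\phi_1|\le(1+1/m)|w|$. Together with \eqref{contr}, this proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Let $m_0<m_1<\cdots$ be the strong records from a large $m_0$ onwards. Start with $\beta=0$ and $\Phi=w$, and apply Lemma \ref{step} repeatedly. By \eqref{gap}, $m_{i+1}\ge m_i^2$, so $\sum\delta_i$ and $\sum\ell_i^{-7}$ are small. The reach therefore stays above $1/2$, and the bound $\|\beta\|_\rho\le1$ persists. Step $k$ produces a multisection in
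\[
\varphi_0\circ\dots\circ\varphi_{k-1}(\{|w|\le e^{-\gamma_k}\}).
\]

By \eqref{div}, the sums $P_k=\sum_{i=1}^k(\gamma_i-1/m_{i-1})$ tend to infinity. So there are arbitrarily large $k$ with $P_k\ge P_j$ for all $0\le j<k$. For such $k$ we have $\gamma_{j+1}+\dots+\gamma_k\ge1/m_j$ for all $j<k$. We may then apply (ii) successively to $\varphi_{k-1},\dots,\varphi_0$. The multisection lies in $\{|v|\le e^{-\gamma_0-\dots-\gamma_k}\}$, and this radius tends to $0$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

Theorem \ref{B} gives (a)$\Rightarrow$(c), and \cite{Og} gives (a)$\Rightarrow$(d). Each of (c) and (d) implies (b). The rest follows from the next proposition. Let $\mathcal B$ be the Banach space of fields $\beta=O(v^2)$ on $L$ with $\|\beta\|_{1/2}<\infty$.

\begin{prop}\label{generic}
If $L$ is non-torsion and not Brjuno, the set of $\beta\in\mathcal B$ for which $C\subset M_\beta$ is foliated is meagre.
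\end{prop}

\begin{proof}
Since $L$ is non-torsion, $\db\Phi=\beta(z,\Phi)$ has a unique equivariant formal solution $\Phi=w+O(w^2)$. Write $\Phi_z=\Phi(z,\cdot)$ and
\[
T_z=\Phi_z\circ\Phi_0^{-1}=v+\sum_{j\ge1}T_j(z)v^{j+1}.
\]
Each $T_j$ is a continuous polynomial of degree at most $j$ in $\beta$. Fix a closed disc $D$, centred at $0$, whose interior contains a closed fundamental domain of $\Lambda$.

\medskip\noindent\emph{Step 1: if $M_\beta$ is foliated, then $\sup_D|T_j|\le K^j$ for some $K$.} (Compare the description of formal foliations in \cite{LTT}.) Near $C$ the foliation is transverse to the fibres. Let $T^*_z$ be the convergent transport along its leaves from $0$ to $z$. The formal series $U_z=\Phi_z^{-1}\circ T_z^*\circ\Phi_0$ has coefficients holomorphic in $z$, and $(\partial_zU_z)\circ U_z^{-1}$ is equivariant. No $L^{-j}$ with $j\ge1$ has a non-zero holomorphic section. Hence $U_z(w)=e^{az}w$ for a constant $a$.

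If $a=0$, then $T=T^*$. If $a\ne0$, choose $\lambda\in\Lambda$ with $|e^{a\lambda}|\ne1$. The series $\Phi_0$ linearizes the hyperbolic germ $\chi_\theta(\lambda)^{-1}T^*_\lambda$, so it converges by Koenigs' theorem. Then $\Phi_z=T_z^*\circ\Phi_0\circ U_z^{-1}$ converges uniformly on $D$, and so does $T_z$.

\medskip\noindent\emph{Step 2: uniformity.} Suppose that the proposition is false. For each $K$, the bounds of Step 1 define a closed subset of $\mathcal B$, so one of these sets contains a ball. Apply Bernstein's growth inequality for polynomials on the complex lines through its centre. With a larger $K$, the bounds then hold for all $\|\beta\|_{1/2}\le2$.

The maps $T_{z'}\circ T_z^{-1}=\Phi_{z'}\circ\Phi_z^{-1}$ are equivariant. Hence there is $r>0$ such that, for all these $\beta$, the sections $z\mapsto T_z(v)$ define a holomorphic foliation of $\{|v|<r\}\subset M_\beta$. It is transverse to the fibres, and its transport maps depend holomorphically on $\beta$.

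\medskip\noindent\emph{Step 3: the obstruction.} By Proposition \ref{small}, some $\beta$ with $\|\beta\|_{1/2}\le1$ has a multisection $\Gamma\subset\{|v|<r\}$. It is an elliptic curve. Over a small disc it consists of disjoint graphs $s_1,\dots,s_m$. For a continuous function $f$ supported in that disc, consider the equivariant extension of
\[
g_j=f(z)\,v^2(v-s_1)^{j+1}\prod_{i\ge2}(v-s_i)^{j+2},\qquad j\ge0 .
\]
Adding a multiple of $g_j$ to $\beta$ preserves $\Gamma$.

The normal bundle of $\Gamma$ is the pull-back of $L$ with the operator $\db-\beta_v|_\Gamma$. It has degree zero, and its class is determined by the mean of $\beta_v$ over $\Gamma$. For a suitable $f$ in $g_0$, the normal bundle $N_t$ for the field $\beta+tg_0$ is therefore a local biholomorphism from the $t$-plane to $\operatorname{Pic}^0(\Gamma)$. In particular $N_t$ is non-trivial for small $t\ne0$.

The lift of $\partial_z$ tangent to the foliation induces a holomorphic section of $N_t$, which must vanish. So $\Gamma$ is a leaf. Its holonomy multipliers are holomorphic in $t$, and they determine $N_t$, so they are not all constant. On a non-empty open set of parameters, one of them thus has modulus different from $1$. Torsion points are dense in $\operatorname{Pic}^0(\Gamma)$. Fix $t$ in this open set such that $N_t$ has finite order $j$.

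For small $t'$, the field $\beta+tg_0+t'g_j$ has the same normal bundle $N_t$ along $\Gamma$. So $\Gamma$ is still a leaf, and by continuity it still has a hyperbolic holonomy map. The holonomy group is abelian, hence linearizable by Koenigs' theorem. Therefore a neighborhood of $\Gamma$ is isomorphic, over $\Gamma$, to a neighborhood of the zero section of $N_t$.

Let $y$ be the fibre coordinate given by this isomorphism for $t'=0$, written in unitary flat frames. In this coordinate the perturbed field is $t'G(z)y^{j+1}+O(y^{j+2})$. Here $G$ is a function on $\Gamma$, supported on the first sheet, where it is $f$ times a continuous function without zeros. Choose the function $f$ in $g_j$ so that $\int_\Gamma G\ne0$.

The linearization for $t'\ne0$ can be normalized as $y+\sum_{i\ge1}\psi_iy^{i+1}$. For $i<j$ we get $\db\psi_i=0$ in the non-trivial bundle $N_t^{-i}$, so $\psi_i=0$. Then $\db\psi_j=t'G$, which contradicts $\int_\Gamma G\ne0$.
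\end{proof}

\begin{cor}\label{cor}
Let $p\colon C\to E$ be a surjective homomorphism with connected fibres from a complex torus to an elliptic curve. Let $L\in\operatorname{Pic}^0(E)$ be non-torsion, and let $N=(p^*L)^{\oplus d}$. Then every embedding of $C$ with normal bundle $N$ is foliated if and only if $L$ is Brjuno.
\end{cor}

\begin{proof}
The map $p^*$ embeds $\operatorname{Pic}^0(E)$ in $\operatorname{Pic}^0(C)$, so sufficiency follows from Theorem \ref{B}. Conversely, let $M_\beta$ be a non-foliated neighborhood of $E$, and put $M=C\times_EM_\beta\times_EL^{\oplus(d-1)}$.

A foliation of $M$ would lift a constant vector field of $C$ lying over $\partial_z$. Restrict this lift to $C\times_EM_\beta$ and project it to $TM_\beta$. The result is constant on the compact fibres of $C\times_EM_\beta\to M_\beta$. It is thus a non-singular holomorphic vector field on $M_\beta$ near $E$, tangent to $E$, which is impossible.
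\end{proof}

\subsection{Proof of Theorem \ref{C}(a)}

Fix a primitive $\nu\in\Lambda^*$. We take $\theta_j=t_j\nu$, and use that $\|t\nu\|\asymp\operatorname{dist}(t,\Z)$.

Let $t_1$ be the golden ratio. Then $\operatorname{dist}(at_1,\Z)\ge c/|a|$ for integers $a\ne0$, and $\operatorname{dist}(at_1,\Z)\le K/a$ for Fibonacci numbers $a$. Choose positive integers $q_k$ such that $q_{k+1}-q_k$ is a Fibonacci number in $[e^{q_k},2e^{q_k}]$. Let $t_2\equiv-\lim q_kt_1$ modulo $1$. With $P_k=(q_k,1,0,\dots,0)$ we have $\|P_k\cdot\theta\|\le Ke^{-q_k}$, so the Brjuno condition fails.

By Borel--Cantelli, we can choose $t_3,\dots,t_d$ so that $\|a\cdot\theta\|\ge c|a|^{-d-1}$ for all $a\in\Z^d$ with $(a_3,\dots,a_d)\ne0$. For the remaining $a$ we use $a=(a_1-a_2q_k)\be_1+a_2P_k$. With $\delta_k=q_k^{-2d-5}$, we obtain for all large $k$
\begin{equation}\label{only}
\|a\cdot\theta\|\ge2\delta_k\qquad\text{if }|a|\le q_k^2+1\text{ and }a\notin\Z P_k .
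\end{equation}
In particular $N$ is non-resonant. Below, only large $k$ are considered.

Take a tree with root multi-index $Q$. Let $n_{k,j}$ be the number of its increments for the parameters $(\delta_k,j)$. Since $\log(1/\delta_{k+1})\le Kq_k$, the logarithm of the weight of the tree is at most
\[
K|Q|+K\sum_{j}\sum_kq_kn_{k,j}.
\]
Fix $j$. The increments with more than $q_k^2$ leaves contribute at most $\sum_k|Q|/q_k$ to the inner sum. Call the others \emph{short}, and let $U_k$ be the union of the short increments of level $k$.

By \eqref{incr} and \eqref{only}, a short increment $I$ of level $k$ has multi-index $bP_k$ or $bP_k+\be_j$, with $b\ge1$. So $|I|\ge q_k$, and the number of its leaves labelled $2$ lies between $1$ and $2|I|/q_k$. The first fact shows that it suffices to prove $\sum_k|U_k|\le2|Q|$.

Let $i<k$. By the second fact, at most $2|I|/q_k$ short increments of level $i$ are contained in $I$. At most two others meet $I$. Indeed, each increment is the set of leaves of a connected region of the tree, the regions of one level are disjoint, and at most two edges leave the region of $I$. Therefore
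\[
\sum_{i<k}|U_i\cap I|\le\frac{4|I|}{q_k}\sum_{i<k}q_i^2\le\frac{|I|}2 .
\]
Thus at least half of $U_k$ lies outside $\bigcup_{i<k}U_i$. This gives $\sum_k|U_k|\le2|Q|$, and (S) holds. \qed

\begin{remark}
The numbers $\eta_Q$ also majorize the linearization of a germ of $(\C^d,0)$ with diagonal linear part $(e^{2\pi it_j})_j$, see \cite{Po}. So the Brjuno condition is not necessary in Siegel's problem either when $d\ge2$.
\end{remark}

\subsection{Proof of Theorem \ref{C}(b)}

Let $\theta_1,\dots,\theta_d$ lie in a Diophantine subspace $V$ of dimension $k$. Choose linear coordinates with $H=\{z_1=\dots=z_k=0\}$, and write $D_l=\db_l+\Xi_l$ as in Lemma \ref{coord}. By real-analyticity we may treat $z$ and $\bar z$ as independent variables, in a complex strip around $\R^{2n}$. We first conjugate $D_l$ to $\db_l$ for all $l>k$.

Expand equivariant vector fields in the monomials $\chi_\xi v^Q\partial_{z_i}$, of \emph{order} $|Q|$, and $\chi_\xi v^Q\partial_{v_j}$, of \emph{order} $|Q|-1$. Orders and frequencies add under brackets. By non-resonance, $\xi\ne0$ for every monomial of positive order. Call a monomial \emph{basic} if $\xi\in V$. Basic monomials commute with $\db_l$ for $l>k$. For the others, $\xi\in(\Lambda^*\setminus V)+V$, and the Diophantine condition gives
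\begin{equation}\label{H}
\bigl|\xi|_H\bigr|\ge c(|\xi|+|Q|)^{-K}.
\end{equation}

Suppose that the $\Xi_l$ with $l>k$ have order at least $p$; this holds initially with $p=1$. For all $i$ and $l$,
\begin{equation}\label{comm}
[\db_i,\Xi_l]-[\db_l,\Xi_i]+[\Xi_i,\Xi_l]=0 .
\end{equation}
Taking $l>k$, we see that the terms of order less than $p$ in every $\Xi_i$ are basic.

We claim that $\Xi_l$, $l>k$, has no basic term of order less than $2p$. Otherwise let $p'<2p$ be the least order of such a term. In order $p'$, the bracket $[\Xi_i,\Xi_l]$ pairs basic terms of $\Xi_i$ with non-basic terms of $\Xi_l$, so it has no basic part. Neither has $[\db_l,\Xi_i]$. By \eqref{comm}, the term in question commutes with every $\db_i$. This contradicts $\xi\ne0$.

For $i,l>k$, equation \eqref{comm} reduces to $\db_i\Xi_l=\db_l\Xi_i$ in orders less than $2p$. Hence there is a field $\psi$, with terms of order in $[p,2p)$, such that $\db_l\psi$ is the part of $\Xi_l$ of order less than $2p$, for every $l>k$. The change of variables $(z,v)\mapsto(z,v)+\psi$, with $\bar z$ fixed, replaces $\Xi_l$ by
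\[
(\mathrm{Id}+\partial_{(z,v)}\psi)^{-1}\bigl(\Xi_l\circ(\mathrm{id}+\psi)-\db_l\psi\bigr).
\]
For $l>k$ this has order at least $2p$.

At the step $p=2^i$, shrink the strip and the radius in $v$ by $c/(i+1)^2$. Let $\alpha_i$ be the supremum of the $\Xi_l$, $l>k$, before that step. By \eqref{H} and Cauchy's estimates, $\psi$ and its derivatives are bounded by $K^{i+1}\alpha_i$ after half of the shrinking. As long as this bound is small compared with $(i+1)^{-2}$, the Schwarz lemma in $v$ gives
\[
\alpha_{i+1}\le K^{i+1}\exp\bigl(-c2^i/(i+1)^2\bigr)\alpha_i .
\]
A dilation of $v$ makes $\alpha_0$ as small as we wish. The smallness condition then holds at every step, and the changes of variables converge on a fixed domain. In the limit, $D_l=\db_l$ for $l>k$.

By \eqref{comm}, the fields $\Xi_1,\dots,\Xi_k$ are now basic. Their coefficients thus depend only on $v$ and on $x=(x_1,\dots,x_k)$, where the $x_a$ form a basis of $V$. So $D_1,\dots,D_k$ project to commuting holomorphic vector fields in the variables $(x,v)$. Along $v=0$ these span the $x$-directions, because $\dim H=n-k$.

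By the Frobenius theorem, they define a $\Lambda$-invariant foliation of codimension $d$ with $\{v=0\}$ as a leaf. Its local first integrals $\Psi(x,v)$ are annihilated by all the $D_l$. Return to the original coordinates and restrict to the locus where $\bar z$ is the conjugate of $z$. By Lemma \ref{coord}, the $\Psi$ become holomorphic submersions on $M$. They define a foliation with $C$ as a leaf.

For the last assertion, take $V=\R\nu$ with $\nu\in\Lambda^*$ primitive, and $\theta_j=t_j\nu$. Choose $1,t_1,\dots,t_d$ rationally independent, with $t_1$ not a Brjuno number. \qed

\end{document}
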